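\documentclass[12pt]{amsart}

\usepackage{amssymb, amsthm, mathtools}
\usepackage{fullpage}
\usepackage{hyperref}

\newtheorem*{theorem*}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\OO}{\mathcal{O}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\fu}{\mathfrak{u}}
\newcommand{\zreg}{\mathfrak{z}_{\mathrm{reg}}}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
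\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Wh}{Wh}
\DeclareMathOperator{\val}{val}

\begin{document}
\title{Jacquet Integrals and Stability of Local Coefficients}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We compute the action of intertwining operators on the Whittaker functionals of a representation induced from a highly ramified twist. The group is any metaplectic cover of any quasi-split $p$-adic group, the parabolic subgroup is arbitrary, and the inducing representation is any representation of finite length. Up to a universal scalar, the answer is the action of one explicit element of the center of the Levi subgroup. To obtain it, we construct vectors on which the Jacquet integral concentrates near a single point.

For the trivial cover, this proves Shahidi's stability conjecture for Langlands--Shahidi $\gamma$-factors in characteristic zero. As an application, the local Langlands correspondence for general linear groups preserves the Langlands--Shahidi factors of all Levi subgroups of type A in split simply connected groups. This includes the exterior cube factors of $\GL_6$, $\GL_7$ and $\GL_8$.
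\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

Take a quasi-split reductive group over a $p$-adic field, or a metaplectic cover of one. The Whittaker functionals on a parabolically induced representation are given by Jacquet integrals. An intertwining operator turns one family of Jacquet integrals into another, and the matrix of this map is called the scattering matrix. The definitions are collected in Appendix~\ref{section:appendix}.

The unramified principal series is the best understood case. For linear groups the scattering matrix is a scalar, and its value is the main input in the Casselman--Shalika formula \cite{CS80}. For covers of the general linear group it was computed by Kazhdan and Patterson \cite{KP84}, and it was identified with an $R$-matrix in \cite{BBB19}. It drives the recursions for Iwahori Whittaker functions in \cite{BBBG20, FFG26}. McNamara \cite{McN11} and Naprienko \cite{Nap21} took a more direct route. They evaluated the Jacquet integral itself, by cutting the unipotent subgroup into cells indexed by Lusztig data and colored Lusztig data.

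For a general inducing representation, much less is known. On a linear group, the scattering matrix is the inverse of Shahidi's local coefficient \cite{Sha81}, from which the Langlands--Shahidi $\gamma$-factors are built \cite{Sha90}. These factors are expected to be Artin factors. Deligne \cite{Del73} showed that after a highly ramified twist an Artin factor depends only on the dimension and the determinant. Accordingly, Shahidi \cite{Sha02} conjectured \textit{stability}: after a highly ramified twist, the $\gamma$-factors of a generic representation depend only on its central character. Stability controls the ramified places in proofs of functoriality by the converse theorem \cite{CKPSS04, AS06}. It is also the main local input in the comparison with Artin factors \cite{Sha12, CST17}.

Stability has been proved one family at a time. Jacquet and Shalika \cite{JS85} treated $\GL_a \times \GL_b$, and Cogdell and Piatetski-Shapiro \cite{CPS98} treated odd orthogonal groups. Later work writes the local coefficient as a Mellin transform of a partial Bessel function \cite{Sha02}. This gave stability under geometric conditions on the parabolic subgroup \cite{CPSS08}, for the exterior and symmetric squares \cite{CST17}, and in further cases such as the Asai factors \cite{Shn18}. That method needs a description of certain unipotent orbits and the asymptotics of Bessel functions. In positive characteristic, Gan and Lomel\'i \cite{GL18} proved stability using the global Langlands parametrization over function fields. To our knowledge, the general case in characteristic zero has remained open.

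\begin{table}[ht]
\begin{tabular}{lc}
Case & Stability \\
\hline
$\GL_a \times \GL_b$ & \cite{JS85} \\
$\GL_1 \times$ classical or general spin group & \cite{CPS98, CKPSS04, AS06, CPSS08} \\
Exterior and symmetric square, Asai & \cite{CST17, Shn18} \\
General case, positive characteristic & \cite{GL18} \\
General case, characteristic zero & this paper \\
All metaplectic covers, characteristic zero & this paper \\
\\
\end{tabular}
\caption{Some results on stability under highly ramified twists}
\end{table}

The goal of this paper is to prove stability for all quasi-split groups and all of their covers at once. As in \cite{McN11, Nap21}, we work directly with the Jacquet integral. In the unramified case many cells contribute to it. After a highly ramified twist, only a neighborhood of one point contributes, so we do not need the cell decomposition itself. The argument has four steps.

\begin{enumerate}
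    \item Find the stationary point of the integral. It is a product along a reduced word.
    \item Construct vectors in the induced representation that transform by a character of a small congruence subgroup.
    \item Show that the images of these vectors under the intertwining operator are supported near the stationary point.
    \item Show that near this point the integrand sees the inducing representation only through one element of the center of the Levi subgroup.
\end{enumerate}

We now state the results. Let $F$ be a finite extension of $\Q_p$ with a non-trivial additive character $\psi_F$. Let $G$ be a quasi-split reductive group over $F$, and let $\widetilde{G}$ be an $n$-fold cover. We allow $n=1$, and we allow $p$ to divide $n$. Let $P = MN$ be a standard parabolic subgroup, and let $w$ be a Weyl group element that sends the simple roots of $M$ to simple roots. For a genuine representation $\pi$ of $\widetilde{M}$ of finite length, the scattering matrix $\tau_w(\pi)$ is an endomorphism of the space $\Wh(\pi)$ of Whittaker functionals.

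Call an $F$-rational character $\nu$ of $M$ \textit{regular} if $\langle \nu, \beta^\vee\rangle \neq 0$ for all roots $\beta$ outside $M$. Let $H_\nu$ be the element of the center of $\mathrm{Lie}(M)$ that is dual to $d\nu$ under a fixed invariant form. For a character $\eta$ of $F^\times$, let $a(\eta)$ be the exponent of its conductor, and choose $c_\eta \in F$ with $\eta(\exp x) = \psi_F(c_\eta x)$ for $x \in p^2\OO$. Every $\pi$ has a finite \textit{level}, see Definition~\ref{def:level}.

\begin{theorem*}[Theorem~\ref{thm:main} and Corollary~\ref{cor:main}]
Let $\nu$ be regular. There is a constant $a_0$ with the following property. Let $a(\eta) \geq a_0$, and let $\widetilde{z} \in \widetilde{M}$ be a lift of
\[
    \prod_{\beta > 0,\ w\beta < 0}\beta^\vee\big(c_\eta\,\beta(H_\nu)\big).
\]
Then there is a scalar $\kappa$, independent of $\pi$, such that
\[
    \tau_w\big(\pi \otimes (\eta\circ\nu)\big)\lambda = \kappa \cdot \lambda \circ \pi(\widetilde{z}), \qquad \lambda \in \Wh(\pi),
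\]
whenever the level $d$ of $\pi$ satisfies $a(\eta) \geq 2d + a_0$.
\end{theorem*}

The product above is central in $M$. So for $n=1$ it acts by the central character, and we obtain Shahidi's conjecture.

\begin{theorem*}[Theorem~\ref{thm:stability}]
Let $P$ be maximal and let $\nu$ be regular. Let $\pi_1, \pi_2$ be irreducible generic representations of $M$ with the same central character. If $\eta$ is sufficiently ramified, then
\[
    \gamma\big(s, \pi_1 \otimes (\eta\circ\nu), r_i, \psi_F\big) = \gamma\big(s, \pi_2 \otimes (\eta\circ\nu), r_i, \psi_F\big)
\]
for every Langlands--Shahidi factor of the pair $(G,M)$.
\end{theorem*}

Combining stability with a global argument, we identify the factors without any twist when $M$ has type A. For the exterior and symmetric squares, this is the main result of \cite{CST17}.

\begin{theorem*}[Theorem~\ref{thm:llc}]
Let $G$ be split, and let $M$ be a maximal Levi subgroup whose derived group is a product of special linear groups. Then the Langlands--Shahidi $\gamma$-factors of $(G,M)$ are the Artin factors given by the local Langlands correspondence for general linear groups.
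\end{theorem*}

\begin{remark}
The characters of congruence subgroups in step (2) are those of Rodier \cite{Rod75} and M{\oe}glin--Waldspurger \cite{MW87}. Step (3) uses Howe's observation \cite{How74} that such characters in a fixed representation are close to nilpotent. The stationary point comes from Kostant's description of regular elements \cite{Kos78}. We were also guided by the microlocal point of view of Nelson and Venkatesh \cite{NV21}. The passage from stability to equality follows the strategy of \cite{Hen10, CST17}.
\end{remark}

\begin{remark}
The first two theorems are proved locally. The third relies on potential automorphy, which we quote. We do not compute the constant $a_0$.
\end{remark}

Throughout, an algebraic group over $F$ and its group of $F$-points are denoted by the same letter. Roots are absolute roots unless we say otherwise.

\section{Explicit Stationary Point}\label{section:point}

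We use the notation of Appendix~\ref{section:appendix}: the Borel subgroup $B = TU^+$, the opposite unipotent subgroup $U$, the parabolic subgroups $P = MN$ and $P' = M'N'$ with $M' = wMw^{-1}$, and the regular nilpotent element $e = \sum e_i$. In this section we work in $G$ and not in the cover.

Let $\zreg$ be the set of $H$ in the center of $\fm$ such that $\beta(H) \neq 0$ for all roots $\beta$ outside $M$. The centralizer of such an $H$ in $G$ is $M$. Put
\begin{equation}\label{eq:z}
    z(H) = \prod_{\beta > 0,\ w\beta < 0}\beta^\vee(\beta(H)), \qquad H \in \zreg.
\end{equation}
The roots in the product lie outside $M$. They are permuted by the Galois group, so $z(H)$ is defined over $F$. They are also permuted by the Weyl group of $M$. On each orbit of this group $\beta(H)$ is constant, and the sum of the coroots in the orbit is a central cocharacter of $M$. Hence $z(H)$ lies in the center $Z_M$ of $M$.

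\begin{proposition}\label{prop:point}
For $H \in \zreg$ there is a unique $u(H) \in U$ such that
\[
    \Ad(u(H))(H+e) = wH + e.
\]
It factors as $u(H) = x_1\,w\,z(H)\,x_2$ with $x_1 \in N'$ and $x_2 \in U^+$. The elements $u(H)$, $x_1$, $x_2$ depend continuously on $H$.
\end{proposition}
\begin{proof}
We work over an algebraic closure. Rationality will follow from uniqueness.

Suppose that $\exp X$ fixes $H+e$, where $0 \neq X \in \fu$. Grade $\fg$ by the height of roots, and let $X_0$ be the non-zero component of $X$ of largest degree. The top component of $\Ad(\exp X)(H+e) - (H+e)$ gives $[X_0,e] = 0$. This is impossible, since $\ad(e)$ is injective on $\fu$. This proves uniqueness.

Let $y_i(x) = \exp(xf_i)$. For any $H_1 \in \ft$ we have
\[
    \Ad(y_i(x))(H_1+e) = H_1 - x\alpha_i^\vee + e + (x\alpha_i(H_1) - x^2)f_i.
\]
For $x = \alpha_i(H_1)$, the right side is $s_iH_1+e$. Choose a reduced word $w = s_{i_l}\cdots s_{i_1}$ and put $\beta_j = s_{i_1}\cdots s_{i_{j-1}}\alpha_{i_j}$. These are the roots in \eqref{eq:z}. Applying the formula $l$ times, we find
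\begin{equation}\label{eq:u}
    u(H) = y_{i_l}(\beta_l(H))\cdots y_{i_1}(\beta_1(H)).
\end{equation}

A computation in $\SL_2$ gives $y_i(x) \in U^+s_i\,\alpha_i^\vee(x)\,U^+$ for $x \neq 0$. Since the word is reduced, $u(H) \in U^+w\,z(H)\,U^+$. In this Bruhat decomposition we take the left factor $x_1$ in $U^+ \cap wUw^{-1}$, which is contained in $N'$. Then $x_1$ and $x_2$ are unique, and they are regular functions of $H \in \zreg$.
\end{proof}

Formula \eqref{eq:u} says that $u(H)$ has Lusztig coordinates $\beta_1(H), \dots, \beta_l(H)$. The next lemma will show that no other point contributes.

\begin{lemma}\label{lem:unique}
Let $H \in \zreg$ and $g \in G$. Suppose that $\Ad(g)(H+e) \in H + e' + \fn$ for a nilpotent element $e'$ of $\fm$. Then $g \in P$.
\end{lemma}
\begin{proof}
The operator $\ad(H+e')$ is invertible on $\fn$ and preserves its central series. By induction along this series, $\Ad(N)(H+e') = H+e'+\fn$. The same holds for the component $e_M$ of $e$ in $\fm$. Hence some $g' \in NgN$ satisfies $\Ad(g')(H+e_M) = H+e'$. Both sides are written in Jordan decomposition, so $g'$ centralizes $H$. Thus $g' \in M$.
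\end{proof}

\section{Localized vectors}\label{section:vectors}

In this section we construct the test vectors and prove the support property. We write $g \cdot f$ for the right translate of a function $f$.

\subsection{Congruence subgroups}
Choose an $\OO$-lattice $L \subset \fg$ that is the sum of its intersections with $\ft$ and with the relative root spaces. Put $L_M = L \cap \fm$, and let $L^*$ be the set of $Y$ with $\psi_F(\langle Y, L\rangle) = 1$. After multiplying $L$ by a large power of $p$, we have the following standard properties for all $k \geq 0$, compare \cite{Rod75, MW87}.

\begin{itemize}
    \item $K_k = \exp(\varpi^kL)$ is a compact open subgroup, and
    \[
        \log(\exp X\exp Y) - X - Y \in \varpi^{2k}L, \qquad X, Y \in \varpi^kL.
    \]
    \item For every standard parabolic subgroup,
    \[
        K_k = (K_k \cap N)(K_k \cap M)(K_k \cap N^-), \qquad K_k \cap M = (K_k \cap U_M)(K_k \cap B_M).
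    \]
    Each factor is the exponential of the corresponding part of $\varpi^kL$.
    \item The canonical lift of Section~\ref{section:covers} is a homomorphism on $K_0$.
    \item $e \in L^*$.
\end{itemize}

We regard $K_k$ as a subgroup of $\widetilde{G}$. For $H \in \ft \cap L^*$, the formula
\[
    \theta_H(\exp X) = \psi_F\big(\varpi^{-2k}\langle H+e, X\rangle\big), \qquad X \in \varpi^kL,
\]
defines a character of $K_k$. It is trivial on $K_k \cap U^+$, and $\theta_0$ is trivial on $K_k \cap B$.

Let $t_k \in \widetilde{T}$ be a lift of $(2\rho^\vee)(\varpi^{-k})$, so that $\Ad(t_k)e = \varpi^{-2k}e$. Put $\psi_k(x) = \psi(t_k^{-1}xt_k)$ for $x \in U$. Then $\theta_H = \psi_k$ on $K_k \cap U$. Note that conjugation by $t_k^{-1}$ contracts $U^+$.

\begin{definition}\label{def:level}
Let $(\pi, V)$ be a genuine representation of $\widetilde{M}$ of finite length. Its \textit{level} is the least $d \geq 0$ such that $V^{K_d \cap M}$ generates $V$ and no non-zero $\lambda \in \Wh(\pi)$ vanishes on $V^{K_d \cap M}$.
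\end{definition}

The level is finite because $\Wh(\pi)$ is finite-dimensional. It does not change under unramified twists.

\begin{definition}\label{def:type}
Let $H \in \zreg \cap L^*$. A character $\chi$ of $M$ has \textit{type $(k,H)$} if
\begin{equation}\label{eq:type}
    \chi(\exp X) = \psi_F\big(\varpi^{-2k}\langle H, X\rangle\big)
\end{equation}
for all $X \in \varpi^kL_M$.
\end{definition}

\subsection{Test vectors}
Let $\chi$ have type $(k,H)$, let $\pi$ have level $d \leq k$, and let $v \in V^{K_d \cap M}$. The vector $\pi(t_k)v$ is fixed by $K_k \cap B_M$. So its projection to the $\theta_0$-eigenspace of $K_k \cap M$ is
\begin{equation}\label{eq:vprime}
    v' = \int_{K_k \cap U_M}\psi_k(u_1)^{-1}\pi(u_1t_k)v\,du_1,
\end{equation}
where the measure has total mass one. Define $\phi_v \in I_P(\pi \otimes \chi)$ to be zero outside $\widetilde{P}K_k$, and
\[
    \phi_v(qj) = \theta_H(j)\,\delta_P^{1/2}(q)\chi(q)\pi(q)v', \qquad q \in \widetilde{P},\ j \in K_k.
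\]
This is well defined, since $\theta_H$ is trivial on $K_k \cap N$ and equals $\chi\theta_0$ on $K_k \cap M$.

\begin{lemma}\label{lem:first}
There is $\kappa_1 \neq 0$, independent of $\pi$, $v$ and $\lambda \in \Wh(\pi)$, such that
\[
    W_\lambda(t_k^{-1}\cdot\phi_v) = \kappa_1\lambda(v).
\]
\end{lemma}
\begin{proof}
Let $f \in I_P(\pi\otimes\chi)$ be supported in $\widetilde{P}N^-$. Conjugating the variable by $t_k$ in \eqref{eq:jacquet} gives
\begin{equation}\label{eq:rescale}
    W_\lambda(t_k^{-1}\cdot f) = c\int_{N^-}\lambda\big(\pi(t_k^{-1})f(x)\big)\psi_k(x)^{-1}\,dx,
\end{equation}
where $c \neq 0$ depends only on $\chi$ and $k$. For $f = \phi_v$, the integrand is supported on $K_k \cap N^-$. There it equals $\lambda(\pi(t_k^{-1})v')$, which is $\lambda(v)$ by \eqref{eq:vprime}.
\end{proof}

\subsection{Support of eigenvectors}
The vector $\phi_v$ has small support by construction. We now show that the transformation law alone forces this. The point is that intertwining operators preserve the transformation law.

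\begin{proposition}\label{prop:support}
Let $\Omega \subset \zreg$ be compact and let $a \geq 0$. There are constants $b \leq k_1$ with the following property. Let $k \geq k_1$ and $H \in \Omega$. Let $\chi$ be a character of $M$ that satisfies \eqref{eq:type} on $\varpi^{k+a}L_M$, and let $(\pi,V)$ be a smooth representation of $\widetilde{M}$ generated by $V^{K_k \cap M}$. Suppose that $f \in I_P(\pi\otimes\chi)$ satisfies
\[
    \exp(X)\cdot f = \psi_F\big(\varpi^{-2k}\langle H+e, X\rangle\big)f, \qquad X \in \varpi^{k+a}L.
\]
Then $f$ is supported in $\widetilde{P}K_{k-b}$.
\end{proposition}
\begin{proof}
Fix a compact set $C \supset K_0$ with $\widetilde{G} = \widetilde{P}C$. Choose $a' \geq a$ such that $\Ad(g^{-1})\varpi^{a'}L \subset \varpi^aL$ for all $g \in C$. All implied constants below are independent of $k, H, \chi, \pi, f$ and $g$.

Let $g \in C$ with $f(g) \neq 0$, and put $Y = \Ad(g)(H+e)$. Let $Y_-$ and $Y_M$ be the components of $Y$ in $\fn^-$ and $\fm$. For $X \in \varpi^{k+a'}L$ we have
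\begin{equation}\label{eq:left}
    f(\exp(X)g) = \psi_F\big(\varpi^{-2k}\langle Y, X\rangle\big)f(g).
\end{equation}
If $X \in \fn$, the left side is $f(g)$. Hence
\begin{equation}\label{eq:yminus}
    Y_- = O(\varpi^k).
\end{equation}

Now take $X \in \fm$ in \eqref{eq:left}. We see that $K_{k+a'} \cap M$ acts on $f(g)$ through $\pi$ by the character
\[
    \vartheta(\exp X) = \psi_F\big(\varpi^{-2k}\langle Y_M - H, X\rangle\big).
\]
So the projector onto the $\vartheta$-eigenspace of $V$ is non-zero. Since $V^{K_k \cap M}$ generates $V$, this projector is non-zero on a vector fixed by $m(K_k \cap M)m^{-1}$ for some $m \in \widetilde{M}$. Therefore $\vartheta(\exp X) = 1$ for all $X \in \varpi^{k+a'}L_M \cap \Ad(m)\varpi^kL_M$. The dual of an intersection of lattices is the sum of the duals, so
\[
    Y_M - H = Z_1 + \Ad(m)Z_2, \qquad Z_1, Z_2 = O(\varpi^k).
\]
Let $Q_1, \dots, Q_l$ be homogeneous generators of positive degree of the algebra of $M$-invariant polynomials on $\fm$. Then $Q_i(Y_M - H - Z_1) = Q_i(Z_2)$. Since $Y_M - H$ is bounded, we get
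\begin{equation}\label{eq:ym}
    Q_i(Y_M - H) = O(\varpi^k), \qquad i = 1, \dots, l.
\end{equation}

The left sides of \eqref{eq:yminus} and \eqref{eq:ym} are continuous functions of $(H,g) \in \Omega \times C$. The common zeros of the $Q_i$ are the nilpotent elements. So by Lemma~\ref{lem:unique} these functions vanish together only when $g \in \widetilde{P}$. Fix an integer $c \geq 0$. On the compact set $\Omega \times (C \setminus \widetilde{P}K_c)$ the maximum of their norms has a positive lower bound. Hence, for $k$ large in terms of $c$, the function $f$ is supported in $\widetilde{P}K_c = \widetilde{P}(K_c \cap N^-)$.

It remains to apply \eqref{eq:yminus} to $g = \exp X$ with $X \in \varpi^cL \cap \fn^-$. Here
\[
    Y_- \equiv [X, H+e] + O(|X|^2) \pmod{\fp}.
\]
The eigenvalues of $\ad(H+e)$ on $\fg/\fp$ are the numbers $\beta(H)$ for the roots $\beta$ of $\fn^-$. So this operator is invertible, and its inverse is bounded for $H \in \Omega$. We choose $c$ so large that the linear term dominates. Then \eqref{eq:yminus} gives $X = O(\varpi^k)$, as required.
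\end{proof}

\section{Computing the scattering matrix}\label{section:calculation}

Recall from \eqref{eq:scattering} that the scattering matrix is defined by $W'_\lambda \circ A_w = W_{\tau_w\lambda}$. We evaluate both sides on the test vectors.

\begin{theorem}[Evaluation of the scattering matrix]\label{thm:main}
Let $\Omega \subset \zreg \cap L^*$ be compact. There is a constant $k_0$ with the following property. Let $k \geq k_0$ and $H \in \Omega$. Let $\chi$ be a character of $M$ of type $(k,H)$, and let $\widetilde{z}$ be a lift of $z(\varpi^{-2k}H)$. Then there is $\kappa \in \C$ such that
\[
    \tau_w(\pi\otimes\chi)\lambda = \kappa\cdot\lambda\circ\pi(\widetilde{z}), \qquad \lambda \in \Wh(\pi),
\]
for every genuine representation $\pi$ of $\widetilde{M}$ of finite length and of level at most $k - k_0$.
\end{theorem}
\begin{proof}
Both sides are rational functions of an unramified twist of $\pi$, and such twists preserve the level. So we may assume that the integral \eqref{eq:intertwiner} converges.

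We call a quantity \textit{universal} if it does not depend on $\pi$, $\lambda$ or $v$. We call an element of $\widetilde{G}$ \textit{small} if it lies in $K_{k-b}$, where $b$ is a constant that is also independent of $k$, $H$ and $\chi$. Products of small elements are small, and so are their conjugates by elements of a fixed compact set. We increase $b$ finitely many times, and we take $k_0$ large compared with its final value.

Let $d$ be the level of $\pi$, let $v \in V^{K_d \cap M}$, and write $t = t_k$ and $\phi = \phi_v$. We will show that
\begin{equation}\label{eq:second}
    W'_\lambda\big(A_w(t^{-1}\cdot\phi)\big) = \kappa_2\,\lambda(\pi(\widetilde{z})v)
\end{equation}
with $\kappa_2$ universal. By Lemma~\ref{lem:first}, the left side equals $\kappa_1(\tau_w\lambda)(v)$. Both $\tau_w\lambda$ and $\lambda\circ\pi(\widetilde{z})$ belong to $\Wh(\pi)$, so they are determined by their values on $V^{K_d \cap M}$. Thus \eqref{eq:second} gives the theorem with $\kappa = \kappa_2/\kappa_1$.

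Let $u = u(H)$. By Proposition~\ref{prop:point}, we have $u = x_1wzx_2$ in $\widetilde{G}$ for a suitable lift $z$ of $z(H)$. The elements $u, x_1, x_2, z$ stay in a fixed compact set.

\begin{description}
\item[Step 1. The Jacquet integral] Put $f = u\cdot A_w\phi$. Since $A_w$ commutes with right translations and $\Ad(u)(H+e) = wH+e$, there is a constant $a$ such that
\[
    \exp(X)\cdot f = \psi_F\big(\varpi^{-2k}\langle wH+e, X\rangle\big)f, \qquad X \in \varpi^{k+a}L.
\]
If $a$ is large enough, then $w\chi$ satisfies \eqref{eq:type} on $\varpi^{k+a}L_{M'}$ with $wH$ in place of $H$. If $k_0$ is large enough, then $K_k \cap M' \subset w(K_d \cap M)w^{-1}$. So Proposition~\ref{prop:support} applies to $P'$, $w\Omega$, $w\pi$ and $w\chi$. It shows that $f$ is supported in $\widetilde{P}'K_{k-b}$, which lies in the open cell.

We have $A_w(t^{-1}\cdot\phi) = (t^{-1}u^{-1}t)\cdot(t^{-1}\cdot f)$. Hence the left side of \eqref{eq:second} equals $\psi_k(u)^{-1}W'_\lambda(t^{-1}\cdot f)$. By \eqref{eq:rescale} for $P'$, this is a universal multiple of
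\begin{equation}\label{eq:outer}
    \int_{K_{k-b} \cap N'^-}\lambda\Big(\pi(w^{-1}t^{-1}w)\,(A_w\phi)(xu)\Big)\psi_k(x)^{-1}\,dx.
\end{equation}

\item[Step 2. The intertwining integral] Let $x$ be as in \eqref{eq:outer}. Put $q = zx_2 \in \widetilde{P}$ and $x' = w^{-1}x_1^{-1}xx_1w$. Then $x'$ is small. Since $A_w\phi$ is left invariant under $x_1 \in N'$, we get
\[
    (A_w\phi)(xu) = \int_{N_w}\phi(yx'q)\,dy.
\]
If the integrand is non-zero, then $y \in \widetilde{P}\,(qK_kq^{-1})\,x'^{-1}$. As $y \in N^-$, this forces $y$ to be small. So the integral runs over a universal compact set, and we may apply $\lambda$ under the integral sign.

For small $y$, the element $q^{-1}yx'q$ is small. Factor it as $j_Nj_Mj_-$ with small factors in $N$, $M$ and $N^-$. If $j_- \notin K_k$, then $\phi(yx'q) = 0$. Otherwise $\phi(yx'q)$ is a universal multiple of $\pi(zx_Mj_M)v'$, where $x_M \in U^+ \cap M$ is the projection of $x_2$ to $M$. We substitute \eqref{eq:vprime}. Then \eqref{eq:outer} becomes an integral, against a universal measure in $(x,y,u_1)$, of the function
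\begin{equation}\label{eq:integrand}
    \lambda\big(\pi(w^{-1}t^{-1}w\cdot z\,x_Mj_Mu_1\cdot t)v\big).
\end{equation}

\item[Step 3. The integrand] The element $x_M(j_Mu_1)x_M^{-1}$ is small and lies over $M$. Write it as $u_2b_2$ with $u_2 \in K_{k-b} \cap U_M$ and $b_2 \in K_{k-b} \cap B_M$. Then $x_Mj_Mu_1 = u_2b_2x_M$. Conjugation by $t^{-1}$ contracts $U^+$, and $x_M$ is bounded. Therefore
\[
    t^{-1}b_2t \in K_{k-b} \cap M, \qquad t^{-1}x_Mt \in K_{2k-b} \cap M.
\]
Both elements fix $v$, because $k - b \geq d$. Next, $w^{-1}t^{-1}wz$ lies in $\widetilde{T}$ and normalizes $U_M$. So we can move $u_2$ to the left, where it acts on $\lambda$ by a value of $\psi$. Thus \eqref{eq:integrand} is a universal multiple of
\[
    \lambda\big(\pi(w^{-1}t^{-1}w\,z\,t)v\big).
\]
\end{description}

Finally, $\rho^\vee - w^{-1}\rho^\vee$ is the sum of the coroots in \eqref{eq:z}. Hence $w^{-1}t^{-1}wzt$ is a lift of $z(\varpi^{-2k}H)$. It differs from $\widetilde{z}$ by an element of $\mu_n$, which acts by a universal scalar. This proves \eqref{eq:second}.
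\end{proof}

\begin{corollary}\label{cor:main}
Let $\nu$ be a regular character of $M$. There is a constant $a_0$ with the following property. Let $a(\eta) \geq a_0$, and let $\widetilde{z}$ be a lift of $z(c_\eta H_\nu)$. Then there is $\kappa \in \C$ such that $\tau_w(\pi\otimes(\eta\circ\nu))\lambda = \kappa\cdot\lambda\circ\pi(\widetilde{z})$ for all $\pi$ whose level $d$ satisfies $a(\eta) \geq 2d+a_0$.
\end{corollary}
\begin{proof}
The number $\beta(H_\nu)$ is a non-zero multiple of $\langle\nu,\beta^\vee\rangle$, so $H_\nu \in \zreg$. Fix $m$ with $\varpi^mH_\nu \in L^*$. Let $\Omega$ be the set of all $cH_\nu$ with $\val(c) \in \{m, m+1\}$. If $a(\eta)$ is large, then $c_\eta H_\nu = \varpi^{-2k}H$ with $H \in \Omega$, and $2k - a(\eta)$ is bounded. Since $\nu(\exp X) = \exp\langle H_\nu, X\rangle$ near zero, the character $\eta\circ\nu$ has type $(k,H)$. Now apply Theorem~\ref{thm:main}.
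\end{proof}

\begin{remark}
On a cover, $\widetilde{Z}_M$ need not be central in $\widetilde{M}$, but it acts on $\Wh(\pi)$. This module plays the role of the central character. By the corollary, an isomorphism of $\widetilde{Z}_M$-modules $\Wh(\pi_1) \cong \Wh(\pi_2)$ identifies the scattering matrices of $\pi_1 \otimes (\eta\circ\nu)$ and $\pi_2 \otimes (\eta\circ\nu)$ for all sufficiently ramified $\eta$.
\end{remark}

\section{Local factors}\label{section:factors}

In this section $n=1$. We write $\omega_\pi$ for the central character of $\pi$ and $\pi_\eta = \pi\otimes(\eta\circ\nu)$. Properties (S1)--(S6) of the Langlands--Shahidi factors are recalled in Section~\ref{section:ls}.

\subsection{Stability}

\begin{theorem}[Stability]\label{thm:stability}
Let $P$ be maximal and let $\nu$ be regular. Let $\pi_1, \pi_2$ be irreducible generic representations of $M$ with $\omega_{\pi_1} = \omega_{\pi_2}$. If $a(\eta)$ is sufficiently large, then
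\[
    \gamma(s,\pi_{1,\eta},r_i,\psi_F) = \gamma(s,\pi_{2,\eta},r_i,\psi_F), \qquad i = 1,\dots,m.
\]
\end{theorem}
\begin{proof}
The adjoint torus permutes the generic characters transitively and acts trivially on $Z_M$. So by (S6) we may assume that $\pi_1$ and $\pi_2$ are generic for the same character.

Apply Corollary~\ref{cor:main} to the contragredients of $\pi_1$ and $\pi_2$, to all of their unramified twists, and to $\eta^{-1}$. The element $\widetilde{z}$ acts by the central character. By \eqref{eq:localcoefficient}, the local coefficients of $\pi_{1,\eta}^\vee$ and $\pi_{2,\eta}^\vee$ agree as functions of $s$. By (S1) with $\psi_F^{-1}$ in place of $\psi_F$, we get
\[
    \prod_{i=1}^{m}\gamma(is,\pi_{1,\eta},r_i,\psi_F) = \prod_{i=1}^{m}\gamma(is,\pi_{2,\eta},r_i,\psi_F).
\]

We finish by induction on $m$. View $\nu$ as a central cocharacter of the dual group of $M$. If it acts on $r_1$ with weight $h$, then it acts on $r_i$ with weight $ih$, and regularity means that $h \neq 0$. So $\nu$ is also regular for the pairs $(G_i,M)$ in (S2). By the induction hypothesis, the factors with $i \geq 2$ agree. Hence the factors with $i=1$ agree as well.
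\end{proof}

\subsection{The local Langlands correspondence}
Let $G$ be split, and let $M$ be a maximal Levi subgroup whose derived group is a product of special linear groups. Fix an embedding
\[
    M \subset \mathbf{M} = \GL_{n_1}\times\dots\times\GL_{n_l}
\]
that identifies the derived groups. One exists: extend the standard representations of the simple factors to $M$, and add a basis of the rational characters of $M$. The dual group of $\mathbf{M}$ maps onto that of $M$. Let $\mathbf{r}_i$ be the pullback of $r_i$. It is irreducible, and its weights have multiplicity one because they are coroots of $G$.

\begin{theorem}\label{thm:llc}
Let $\Pi$ be an irreducible generic representation of $\mathbf{M}$ with Langlands parameter $\varphi$, and let $\pi$ be a generic constituent of its restriction to $M$. Then
\[
    \gamma(s,\pi,r_i,\psi_F) = \gamma(s,\mathbf{r}_i\circ\varphi,\psi_F), \qquad i = 1,\dots,m.
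\]
\end{theorem}

The proof in \cite{CST17} uses Brauer induction on $\varphi$, which requires groups of arbitrarily large rank. This is not available for exceptional groups, so we use the following two results instead. Let $E$ be an imaginary CM field with maximal totally real subfield $E^+$. The terminology is that of \cite[Sections 2.1 and 5.1]{BLGGT14}.

\begin{description}
    \item[(G1)] Let $\Sigma$ be a regular algebraic, conjugate self-dual, cuspidal representation of $\GL_a(\A_E)$. There is a pure, totally odd, polarized weakly compatible system of Galois representations attached to $\Sigma|\det|^{(1-a)/2}$. It matches this representation at all finite places under the local Langlands correspondence, and its Hodge--Tate weights are given by the archimedean parameters. See \cite[Theorem 2.1.1]{BLGGT14}.
    \item[(G2)] Let $R$ be a pure, regular, totally odd, polarized weakly compatible system over $E$. Then its completed $L$-function is meromorphic and satisfies $\Lambda(R,s) = \varepsilon(R,s)\Lambda(R^\vee,1-s)$. See \cite[Corollary 2.2]{PT15}.
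\end{description}

\begin{proof}[Proof of Theorem~\ref{thm:llc}]
Fix a character $\nu$ of $\mathbf{M}$ whose restriction to $M$ is regular. Twisting $\Pi$ by $\eta\circ\nu$ twists $\mathbf{r}_i\circ\varphi$ by $\eta^h$ for an integer $h \neq 0$.

\begin{description}
\item[Step 1. Highly ramified twists] Let $\Pi_0$ be the generic constituent of a principal series of $\mathbf{M}$ with the same central character as $\Pi$, and let $\varphi_0$ be its parameter. By (S4), the theorem holds for all twists of $\Pi_0$. The representations $\mathbf{r}_i\circ\varphi$ and $\mathbf{r}_i\circ\varphi_0$ have the same dimension and determinant. So by \cite[Lemme 4.16]{Del73} their highly ramified twists have the same $\gamma$-factor. Note that $\eta^h$ is highly ramified when $\eta$ is, since $F$ has characteristic zero. Together with Theorem~\ref{thm:stability}, this proves the theorem for $\Pi_\eta$ when $a(\eta)$ is large.

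\item[Step 2. Globalization] By (S3), we may assume that $\Pi = \Pi_1\boxtimes\dots\boxtimes\Pi_l$ is supercuspidal. By (S6), we are free to change $\psi_F$, to change the constituent $\pi$, and to twist $\Pi$ by an unramified character.

Choose $E$ with $[E^+:\Q]$ divisible by $4$ and with a place $v$, split over $E^+$, such that $E_v = F$. Consider a totally definite unitary group in $n_j$ variables for $E/E^+$, quasi-split at the finite places. For small enough level at an auxiliary place, it has automorphic forms of any given weight that contain a type of $\Pi_j$ at $v$. Base change \cite[Corollaire 5.3]{Lab11} gives a regular algebraic, conjugate self-dual representation $\Sigma_j$ of $\GL_{n_j}(\A_E)$ whose component at $v$ is an unramified twist of $\Pi_j$. It is cuspidal because $\Pi_j$ is supercuspidal. Put $\Sigma = \boxtimes_j\,\Sigma_j|\det|^{(1-n_j)/2}$.

The groups $M$ and $\mathbf{M}$ have the same unipotent subgroups. So the restrictions to $M(\A_E)$ of the forms in $\Sigma$ are cuspidal, and some of them have a non-zero Whittaker coefficient. An irreducible generic summand gives a globally generic cuspidal representation $\sigma$ of $M(\A_E)$. Each $\sigma_x$ is a constituent of the restriction of $\Sigma_x$.

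\item[Step 3. The Galois side] Let $R$ be the compatible system obtained by applying $\mathbf{r}_i$ to the systems given by (G1). It is pure, since $\mathbf{r}_i$ is homogeneous in each factor. The weights of $\mathbf{r}_i$ are distinct. So $R$ is regular if the weights of the $\Sigma_j$ avoid finitely many hyperplanes, and we choose them in this way.

The space of $\mathbf{r}_i$ has a non-degenerate symmetric form for which transposition is the adjoint. Hence the symmetric pairings that polarize the systems in (G1) induce a symmetric pairing that polarizes $R$. Here we multiply the multiplier by the quadratic character of $E/E^+$ if its sign requires it. So $R$ is totally odd and polarized. The same is true of $R\otimes\eta^h$ for every Hecke character $\eta$ of finite order. Indeed, the multiplier changes by the restriction of $\eta^h$ to the ideles of $E^+$, which is trivial at the infinite places. Thus (G2) applies to $R\otimes\eta^h$.

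\item[Step 4. Comparison] Let $S_0$ be the set of finite places $x \neq v$ where $\Sigma$ is ramified. By the Grunwald--Wang theorem, we can choose $\eta$ of finite order with $\eta_v = 1$ and with $\eta_x$ so ramified that Step 1 applies at each $x \in S_0$. The partial $L$-functions of $(\sigma_\eta, r_i)$ and $R\otimes\eta^h$ coincide, and so do those of their duals. By (S5) and (G2), for a large finite set $S$ of places,
\[
    \prod_{x \in S}\gamma(s,\sigma_{\eta,x},r_i,\psi_x) = \prod_{x \in S}\gamma(s,R_x\otimes\eta_x^h,\psi_x).
\]
The factors at $x \in S_0$ agree by Step 1. Every other place $x \neq v$ is archimedean, or else $\sigma_{\eta,x}$ is a constituent of a principal series. There the factors agree by (S4). Hence they agree at $v$. \qedhere
\end{description}
\end{proof}

\begin{remark}
For tempered $\Pi$, the $L$-factor on each side is read off from the zeros of the $\gamma$-factor. So the $L$-factors and the $\varepsilon$-factors agree as well.
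\end{remark}

\section{Examples}\label{section:examples}

In the first two examples the invariant form is the trace form. We write $c = c_\eta$.

\begin{example}
Let $G = \SL_2$ and $n=1$. Identify $M = T$ with $F^\times$ by $\alpha^\vee$, and let $\nu$ be the identity. Then $\alpha(H_\nu) = 1$, and Proposition~\ref{prop:point} reads
\[
    u(cH_\nu) = \begin{pmatrix}1 & 0\\ c & 1\end{pmatrix} = \begin{pmatrix}1 & c^{-1}\\ 0 & 1\end{pmatrix}\begin{pmatrix}0 & -1\\ 1 & 0\end{pmatrix}\begin{pmatrix}c & 0\\ 0 & c^{-1}\end{pmatrix}\begin{pmatrix}1 & c^{-1}\\ 0 & 1\end{pmatrix}.
\]
So $z(cH_\nu) = \alpha^\vee(c)$. As a check, a change of variables in \eqref{eq:intertwiner} gives
\[
    \tau_w(\pi\eta) = \int_{F^\times}\pi(x)\eta(x)\psi_F(-x)\,\frac{dx}{|x|}.
\]
This Gauss sum concentrates at $x = c$, so $\tau_w(\pi\eta) = \pi(c)\tau_w(\eta)$ for large $a(\eta)$. This agrees with Corollary~\ref{cor:main}.
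\end{example}

\begin{example}
Let $\widetilde{G}$ be any cover of $\GL_{a+b}$, let $M = \GL_a\times\GL_b$, and let $w$ exchange the blocks. Let $\nu$ be the determinant of the first block. Then $\beta(H_\nu) = 1$ for all $ab$ roots in \eqref{eq:z}, and
\[
    z(cH_\nu) = \begin{pmatrix}c^{b}I_a & 0\\ 0 & c^{-a}I_b\end{pmatrix}.
\]
For $n=1$ and $\pi = \pi_1\boxtimes\pi_2$, the scattering matrix is $\kappa\,\omega_{\pi_1}(c)^b\omega_{\pi_2}(c)^{-a}$. This is the result of Jacquet and Shalika \cite{JS85}. For $n>1$, the lift of this matrix need not act on $\Wh(\pi)$ by a scalar.
\end{example}

\begin{example}
Let $G$ be simply connected of type $E_a$ with $a = 6,7,8$, and let $M$ have type $A_{a-1}$. Then $r_1$ gives the exterior cube of $\GL_a$. Theorem~\ref{thm:llc} says that
\[
    \gamma(s,\Pi,\Lambda^3,\psi_F) = \gamma(s,\Lambda^3\varphi,\psi_F)
\]
for every irreducible generic representation $\Pi$ of $\GL_a(F)$ and every $p$. If we remove the branch node of the Dynkin diagram instead, we get the same equality for the triple products on $\GL_2\times\GL_3\times\GL_{a-3}$.
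\end{example}

\appendix
\section{Metaplectic groups and Whittaker functionals}\label{section:appendix}

Here we fix the notation and recall the standard facts used above.

\subsection{Quasi-split groups}
Let $F$ be a finite extension of $\Q_p$ with ring of integers $\OO$ and uniformizer $\varpi$. Let $G$ be a connected quasi-split reductive group over $F$ with Borel subgroup $B = TU^+$. As in \cite{Nap21}, the letter $U$ denotes the \textit{opposite} unipotent subgroup. Lie algebras are denoted by gothic letters, and $2\rho^\vee$ is the sum of the positive coroots.

Fix a non-degenerate invariant symmetric form $\langle\cdot,\cdot\rangle$ on $\fg$ over $F$. Fix a pinning over $F$, that is, a Galois-stable family of $\mathfrak{sl}_2$-triples $(e_i,\alpha_i^\vee,f_i)$ for the simple roots $\alpha_i$. Put $e = \sum e_i$ and
\[
    \psi(\exp X) = \psi_F(\langle e, X\rangle), \qquad X \in \fu.
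\]
This is a generic character of $U$, and every generic character comes from some pinning.

Let $s_i$ be the image of $\begin{psmallmatrix}0 & -1\\ 1 & 0\end{psmallmatrix}$ for the $i$-th triple. We represent an element of the relative Weyl group by the product of the $s_i$ along a reduced word in the absolute Weyl group. This representative is defined over $F$. If $w\alpha_i = \alpha_j$, then $\Ad(w)e_i = e_j$, see \cite[Section 9.3]{Spr98}.

For a standard parabolic subgroup $P = MN \supset B$, let $N^- \subset U$ be the opposite radical, and put $U_M = U \cap M$ and $B_M = B \cap M$. We fix $w$ that sends the simple roots of $M$ to simple roots, and we let $P' = M'N'$ be the standard parabolic subgroup with $M' = wMw^{-1}$. Then $\psi(wxw^{-1}) = \psi(x)$ for $x \in U_M$.

\subsection{Covers}\label{section:covers}
By an $n$-fold cover we mean a topological central extension $\widetilde{G}$ of $G$ by the group $\mu_n \subset \C^\times$. It splits over an open subgroup. A tilde over a subgroup denotes its preimage. A representation is \textit{genuine} if $\mu_n$ acts by the inclusion into $\C^\times$. We fix a lift of $w$ and denote it by the same letter.

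If $X \in \fg$ is nilpotent or sufficiently close to zero, the \textit{canonical lift} of $\exp X$ is the $n$-th power of any lift of $\exp(X/n)$. It is compatible with conjugation. It is a homomorphism on $U$, on $U^+$, and on a sufficiently small open subgroup, since it agrees there with any splitting. We use it to view these groups inside $\widetilde{G}$.

\subsection{Jacquet integrals and the scattering matrix}
Let $(\sigma,V)$ be a genuine representation of $\widetilde{M}$ of finite length. Let $\Wh(\sigma)$ be the space of linear forms $\lambda$ on $V$ with $\lambda\circ\sigma(x) = \psi(x)\lambda$ for $x \in U_M$. It is finite-dimensional \cite{MW87, Pat15}. For $n=1$ and irreducible $\sigma$, its dimension is at most one. Twisting $\sigma$ by a character of $M$ does not change this space.

Let $I_P(\sigma)$ be the normalized induced representation. For $\lambda \in \Wh(\sigma)$ and $f \in I_P(\sigma)$ supported in the open cell $\widetilde{P}N^-$, the \textit{Jacquet integral} is
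\begin{equation}\label{eq:jacquet}
    W_\lambda(f) = \int_{N^-}\lambda(f(x))\psi(x)^{-1}\,dx.
\end{equation}
By Rodier's heredity theorem, $W_\lambda$ extends uniquely to a $(U,\psi)$-equivariant functional on $I_P(\sigma)$, and every such functional is $W_\lambda$ for a unique $\lambda$. See \cite{Rod73, CS80}, and \cite{Ban98, GSS23} for covers.

Put $(w\sigma)(m) = \sigma(w^{-1}mw)$ for $m \in \widetilde{M}'$. Then $\Wh(w\sigma) = \Wh(\sigma)$. We write $W'_\lambda$ for the Jacquet integrals on $I_{P'}(w\sigma)$. Let $N_w = U \cap w^{-1}U^+w$, which is a subgroup of $N^-$. The intertwining operator $A_w\colon I_P(\sigma) \to I_{P'}(w\sigma)$ is
\begin{equation}\label{eq:intertwiner}
    (A_wf)(g) = \int_{N_w}f(yw^{-1}g)\,dy.
\end{equation}
It converges for the unramified twists of $\sigma$ in an open cone, and it continues rationally to all of them \cite{Sha81, Li12}. The \textit{scattering matrix} is the endomorphism $\tau_w(\sigma)$ of $\Wh(\sigma)$ defined by
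\begin{equation}\label{eq:scattering}
    W'_\lambda\circ A_w = W_{\tau_w(\sigma)\lambda}.
\end{equation}
It is a rational function of the unramified twist.

\subsection{Langlands--Shahidi factors}\label{section:ls}
Let $n=1$ and let $\sigma$ be irreducible and generic. Shahidi \cite{Sha81} writes Jacquet integrals over $U^+$, with long Weyl group elements inserted. Translating by these elements gives \eqref{eq:jacquet}, and different compatible choices of representatives differ by an element of $Z_M$. So his local coefficient is
\begin{equation}\label{eq:localcoefficient}
    C(\sigma) = c_0\,\omega_\sigma(z_0)\,\tau_w(\sigma)^{-1},
\end{equation}
where $c_0 \neq 0$ and $z_0 \in Z_M$ do not depend on $\sigma$.

Let $P$ be maximal, and let $r_1\oplus\dots\oplus r_m$ be the action of ${}^LM$ on the Lie algebra of ${}^LN$, graded in the usual way. We use the following properties of the factors $\gamma(s,\pi,r_i,\psi_F)$. See \cite[Section 3 and Proposition 4.1]{Sha90} and \cite[Chapter 8]{Sha10}.

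\begin{description}
    \item[(S1)] Let $w$ be the product of the long elements of $G$ and $M$. Along the standard line of unramified twists of $\pi$, the local coefficient is $\prod_{i}\gamma(is,\pi^\vee,r_i,\psi_F^{-1})$ times a constant independent of $\pi$.
    \item[(S2)] For $i \geq 2$ there is a quasi-split group $G_i$ with $M$ as a maximal Levi subgroup and with a smaller value of $m$. Its first representation is $r_i$, and its first factor is $\gamma(s,\pi,r_i,\psi_F)$.
    \item[(S3)] Let $\pi$ have supercuspidal support $(M_1,\pi_1)$. Then $\gamma(s,\pi,r_i,\psi_F)$ is a product of factors of $\pi_1$ for Levi subgroups of $G$ in which $M_1$ is maximal. The product follows the decomposition of $r_i$ under ${}^LM_1$.
    \item[(S4)] For constituents of principal series, and over archimedean fields, the factors are the Artin factors.
    \item[(S5)] Let $\sigma$ be a globally generic cuspidal representation over a number field, and let $S$ be a large finite set of places. Then
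    \[
        L^S(s,\sigma,r_i) = \prod_{x \in S}\gamma(s,\sigma_x,r_i,\psi_x)\cdot L^S(1-s,\sigma^\vee,r_i).
    \]
    \item[(S6)] The factors do not change when $\pi$ is conjugated by an $F$-point of the adjoint torus. Under an unramified twist or a change of $\psi_F$, they transform in the same way as the Artin factors.
\end{description}

\end{document}
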